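# Cocycle conjugacy of $E_0$-semigroups is a complete orbit equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact complexity of classifying $E_0$-semigroups on $B(\ell^2)$ up to cocycle conjugacy. In each of the types $\mathrm{II}_n$ and $\mathrm{III}$, the problem is complete among orbit equivalence relations of Polish group actions. It is therefore equivalent to classifying all separable $C^*$-algebras. The proof uses a new theorem on topological groups, which answers a question of Kechris: every Polish group is a quotient of a closed subgroup of the unitary group.

## 1. Introduction

An $E_0$-semigroup is a pointwise weakly continuous semigroup $(\alpha_t)_{t\ge0}$ of unital normal $*$-endomorphisms of $B(\ell^2)$. These semigroups arise as minimal dilations of quantum Markov semigroups [A1]. Arveson wrote that "the fundamental problem in the theory of $E_0$-semigroups is to find a complete set of computable invariants for cocycle conjugacy" (quoted in [Ts, §2]).

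**Previous results.** Arveson reduced the problem to isomorphism of product systems and classified type I by the index [A2]. The remaining types are $\mathrm{II}_n$ $(0\le n\le\infty)$ and $\mathrm{III}$.

- Powers constructed the first examples of types III and II [P1, P2].
- Tsirelson constructed a continuum of non-isomorphic systems of types $\mathrm{II}_0$ and III [Ts]. Further type III examples appear in [IS] and, recently, [Fl].
- Liebscher developed random-set invariants and reduced the general classification problem to type $\mathrm{II}_0$ [Li].
- Gauge groups have been determined for type I [A2] and for special families of type II (see [JM]).

I know of no earlier determination of the complexity of the problem, or proof that cocycle conjugacy is non-Borel.

Kechris asked whether every Polish group is a quotient of a closed subgroup of $U(\ell^2)$ (see [Us]). Gao and Pestov [GP] proved this for abelian groups. They also recorded the related problem of whether every orbit equivalence relation reduces to one induced by $U(\ell^2)$.

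**New results.** A *Borel reduction* of an equivalence relation $R$ to another one $R'$ is a Borel map $f$ with $xRy\iff f(x)R'f(y)$. The standard Borel space of $E_0$-semigroups is described in §4.

**Theorem A.**

1. Cocycle conjugacy of $E_0$-semigroups is Borel reducible to the orbit relation of a continuous action of $U(\ell^2)$ on a Polish space.
2. Fix one of the types $\mathrm{II}_0,\mathrm{II}_1,\dots,\mathrm{II}_\infty,\mathrm{III}$, and a Borel action of a Polish group $G$ on a standard Borel space $M$. There is a Borel map $z\mapsto\alpha^z$ from $M$ to $E_0$-semigroups of that type such that $\alpha^z$ and $\alpha^{z'}$ are cocycle conjugate if and only if $z'\in Gz$.

Thus cocycle conjugacy is a *complete orbit equivalence relation*. It is Borel bireducible with isomorphism of separable $C^*$-algebras [Sa] and with homeomorphism of compact metric spaces [Zi]. By standard results [Ga], it is a complete analytic set and is not classifiable by countable structures. In no type other than I can one assign, in a Borel way, complete invariants such as real numbers, countable groups, measure classes, or self-adjoint operators up to unitary equivalence.

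**Theorem B.** Every Polish group is a topological quotient of a closed subgroup of $\ell^2\rtimes S_\infty$, and hence of a closed subgroup of $U(\ell^2)$.

Product subsystems correspond to the projective cocycles of [A1]. The next theorem says that the whole classification problem reappears above any prescribed subsystem.

**Theorem C.** For every product system $F$ there is a Borel operation $E\mapsto W_F(E)$ on product systems with the following properties. The system $W_F(E)$ properly contains $F$, all its units lie in $F$, and
$$W_F(E)\cong W_F(E')\iff E\cong E'.$$

**Corollary D.** Conjugacy of $E_0$-semigroups is also a complete orbit equivalence relation. Every Polish group is a continuous homomorphic image of the gauge group of an $E_0$-semigroup of type $\mathrm{II}_\infty$.

**Method and credit.** Sections 2 and 3 reduce every orbit relation to equivalence of real sequences modulo $\ell^2$ and a closed group of permutations. They use the familiar Hilbert space action defined by the walls of a median graph [NR], and a matching argument of Weyl–von Neumann type. Sections 5 and 6 encode such sequences in product systems. That construction builds on Tsirelson's random sets, which use ideas of Vershik and Warren [Ts], and on Liebscher's direct integrals [Li]. For trivial $F$, Theorem C is a Borel version of Liebscher's reduction. Section 7 uses Schmidt ranks to make $F$ recognizable inside $W_F(E)$, even when there are no units.

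## 2. Polish groups and median graphs

Let $X$ be a countably infinite set. Permutations act on $\mathbb R^X$ by $(\sigma a)_{\sigma x}=a_x$. For a closed subgroup $N\le\mathrm{Sym}(X)$ and $o\in\mathbb R^X$, put
$$\Gamma(N,o)=\{\sigma\in N:\ \sigma o-o\in\ell^2(X)\}.$$
The map $\sigma\mapsto(\sigma o-o,\sigma)$ identifies this group with a closed subgroup of $\ell^2(X;\mathbb R)\rtimes\mathrm{Sym}(X)$. We give it that Polish topology.

**Theorem 2.1.** For every Polish group $G$ there are $X$, $N$, a point $o\in[0,1]^X$, and a continuous open surjective homomorphism $q:\Gamma(N,o)\to G$. Moreover, for every continuous homomorphism $\rho:G\to S_\infty$, the map $\rho q$ extends to a continuous homomorphism $N\to S_\infty$.

This implies Theorem B. Indeed, $\ell^2\rtimes S_\infty$ is a closed group of affine isometries of real Hilbert space, and the exponential representation on Fock space embeds the group of all such isometries as a closed subgroup of the unitary group.

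A connected graph is *median* if any three vertices have a unique vertex, their *median*, lying on a geodesic between each two of them. A *wall* is a class of edges for the equivalence relation generated by being opposite in a 4-cycle. We use these standard facts [BC, Ro].

- **(M1)** Deleting a wall leaves two components, its *half-spaces*. A path is geodesic exactly when it crosses no wall twice. Hence distance is the number of separating walls, and a median lies on the majority side of every wall.
- **(M2)** Every finite set lies in a finite convex set.
- **(M3)** Convex subgraphs and products of median graphs are median. Gluing two median graphs along isomorphic nonempty convex subgraphs gives a median graph in which both are convex.

### Proof of Theorem 2.1

Fix a compatible left-invariant metric $d<1/2$ on $G$, and write $|g|=d(g,1)$.

**Step 1: the graph.** We construct countable free groups $\{1\}=\Phi_0\subset\Phi_1\subset\cdots$, compatible homomorphisms $q:\Phi_k\to G$, and left-invariant median graphs $Y_k$ with vertex set $\Phi_k$. Each edge will have a *level*, invariant under left translation. Fix an enumeration of each $\Phi_k$ when it is constructed.

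Given stage $k-1$, choose a finite convex set $A_k\subset Y_{k-1}$ as follows. Put $A_1=\{1\}$. For $k\geq2$, require $A_k$ to contain $A_{k-1}$, an edge of level $k-1$, and the first $k$ elements of each $\Phi_j$ with $1\le j<k$. Put
$$O_k=\{g\in G:\ |q(a)^{-1}g\,q(a)|<2^{-k}\text{ for all }a\in A_k\}.$$
This is an open neighbourhood of $1$, and $O_1=G$.

Form $\Phi_k$ by freely adjoining a countably infinite set $S_k$ to $\Phi_{k-1}$. Extend $q$ so that $q(S_k)$ is a dense subset of $O_k$. Let $Y_k$ consist of the translates of $Y_{k-1}$, together with the new edges
$$\{pa,\ pta\}\qquad(p\in\Phi_k,\ t\in S_k,\ a\in A_k),$$
which have level $k$.

For fixed $(p,t)$, these edges are the rungs of a prism $A_k\times\{0,1\}$ joining $pY_{k-1}$ to $ptY_{k-1}$. The graph whose vertices are the translates and whose edges are the prisms is a tree, by the normal form for free products. Attach the pieces one at a time and apply (M3). It follows that $Y_k$ is median and contains $Y_{k-1}$ as a convex subgraph. Hence $Y=\bigcup Y_k$ is a median graph on $\Phi=\bigcup\Phi_k$, and the sets $A_k$ exhaust it. It has two further properties.

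- **(P1)** If $\{y,y'\}$ has level $k$, then $|q(y^{-1}y')|<2^{-k}$.
- **(P2)** Every 4-cycle has the form $pa,\ pa',\ pta',\ pta$, with $t\in S_k$ and $\{a,a'\}$ an edge of $A_k$.

Property (P1) follows from the definition of $O_k$. For (P2), let $k$ be the highest level in the cycle, and translate the cycle into $Y_k$. A closed walk in a tree crosses each edge an even number of times, so the cycle contains two rungs of one prism. These rungs are disjoint. The other two edges must then lie in the ends of that prism.

By (P2), all edges of a wall have the same level, and the two walls of a 4-cycle have different levels.

**Step 2: the affine action.** Let $X$ be the set of half-spaces, and let $N$ be the closure of $\Phi$ in $\mathrm{Sym}(X)$. For a half-space $h$ of level $k$, put $o_h=2^{-k/2}$ if $1\in h$, and $o_h=0$ otherwise.

For $w\in\Phi$, the vectors $wo$ and $o$ differ exactly at the half-spaces of the walls separating $1$ from $w$. Thus $\Phi$ embeds in $\Gamma:=\Gamma(N,o)$. Applying (P1) along a geodesic gives
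$$|q(w)|\le\|wo-o\|^2. \tag{2.1}$$

Say that a wall *cuts* a subgraph if it contains one of its edges. Let $X_k$ be the finite set of half-spaces of walls cutting $A_k$. These sets increase to $X$. Let $\Lambda_k\le\Phi$ be the pointwise stabilizer of $X_k$. The prisms show that
$$S_k\subset\Lambda_k,\qquad \|to-o\|^2=2^{1-k}\quad(t\in S_k). \tag{2.2}$$

**Step 3: if $w\in\Lambda_k$, then every geodesic from $1$ to $w$ lies in $\Lambda_k$ and uses only edges of level at least $k$.**

Write $A=A_k$. Let $\{1,p\}$ be the first edge of the geodesic and $U$ its wall. Since $w\in\Lambda_k$, the same walls cut $A$ and $wA$, and none of them separates a vertex $b$ from $wb$. The wall $U$ separates $1$ from $w$, so it cuts neither $A$ nor $wA$. It therefore separates these two connected sets.

Suppose that $b\in A$, that $\{b,b'\}\in U$, and that $\{b,c\}$ is an edge of $A$ with wall $U'$. Let $c'$ be the median of $c,b',wc$. By the majority rule, only $U$ separates $c'$ from $c$, and only $U'$ separates $c'$ from $b'$. Thus $b,c,c',b'$ is a 4-cycle.

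Starting from $b=1$ and using connectedness, we find that every $b\in A$ has a unique neighbour $b'$ across $U$, and that every edge of $A$ lies in such a cycle. Since $A$ contains edges of every level below $k$, the wall $U$ has level at least $k$.

Hence $\{b,c\}$ and $\{b',c'\}$ are the lower-level edges of their cycle, and (P2) gives $b'^{-1}c'=b^{-1}c$. It follows that $b'=pb$ for all $b\in A$. So $p$ carries each oriented edge of $A$ to a parallel edge, and $p\in\Lambda_k$. Repeat the argument with $p^{-1}w$.

**Step 4: $\Phi$ is dense in $\Gamma$.** Let $\sigma\in\Gamma$ and fix $k$. Choose $v\in\Phi$ agreeing with $\sigma$ on $X_k$. Then $\tau=v^{-1}\sigma$ is a limit in $N$ of elements $w_n\in\Lambda_k$.

For $\gamma\in N$, let $D(\gamma)$ be the support of $\gamma o-o$. Each $D(w_n)$ is finite, and these sets converge pointwise to $D(\tau)$. For $m$ sufficiently large in terms of $n$, the median $y_n$ of $1,w_n,w_m$ therefore satisfies
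$$D(y_n)=D(w_n)\cap D(w_m)=D(w_n)\cap D(\tau).$$
By Step 3, $y_n\in\Lambda_k$. Since $N$ preserves levels and $\tau o-o\in\ell^2$, dominated convergence gives
$$\|\tau o-y_no\|^2=\sum_{h\in D(\tau)\setminus D(w_n)}2^{-\operatorname{level}(h)}\longrightarrow0.$$
Thus $vy_n$ agrees with $\sigma$ on $X_k$, and $\|vy_no-\sigma o\|\to0$. This proves density.

**Step 5: the quotient map.** A continuous homomorphism from a dense subgroup into a Polish group extends continuously to the whole group. By (2.1) and Step 4, $q$ therefore extends to $\Gamma$.

By (2.2), every identity neighbourhood in $\Gamma$ contains some $S_k$, so the closure of its image contains $O_k$. Consequently, the preimage of a closed nowhere dense subset of $G$ is nowhere dense. By Baire's theorem, the analytic subgroup $q(\Gamma)$ is nonmeagre, and by Pettis's theorem it is open. It is also dense, because $O_1=G$. Hence $q$ is surjective, and it is open by the open mapping theorem for Polish groups.

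Finally, every open subgroup of $G$ contains a ball of radius $2^{-k}$ for some $k$. By Step 3 and (P1), it then contains $q(\Lambda_k)$. Thus $\rho q$ is continuous on $\Phi$ for the topology of $N$, and extends continuously to $N$. By Step 4, the extension agrees with $\rho q$ on $\Gamma$. ∎

## 3. Sequences modulo $\ell^2$ and permutations

For $a,a'\in[0,1]^X$, write $a\sim_N a'$ if $\sigma a-a'\in\ell^2(X)$ for some $\sigma\in N$.

**Theorem 3.1.** Every orbit relation of a Borel action of a Polish group is Borel reducible to $\sim_N$, for some countably infinite $X$ and closed $N\le\mathrm{Sym}(X)$.

*Proof.* Every Borel $G$-space has an equivariant Borel embedding into a compact metrizable $G$-space [BK, §2.6]. So assume that $G$ acts continuously on a compact metrizable space $M$. Let $(f_i)_{i\in\mathbb N}$ list a countable dense subset of $C(M,[0,1])$, with each member repeated infinitely often. Write $(gf)(z)=f(g^{-1}z)$, and put
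$$G'=\Big\{(g,\pi)\in G\times S_\infty:\ \sum_i\|gf_i-f_{\pi i}\|_\infty^2<\infty\Big\}.$$

The group $G\times S_\infty$ acts on sequences by $((g,\pi)\xi)_{\pi i}=g\xi_i$. The cocycle $(g,\pi)f-f$ identifies $G'$ with a closed subgroup of the Polish group $\ell^2(\mathbb N;C(M))\rtimes(G\times S_\infty)$. Give $G'$ this topology.

The projection $G'\to G$ is onto. Indeed, every tail of $(f_i)$ and of $(gf_i)$ is dense. A back-and-forth construction therefore gives a bijection $\pi$ whose $n$th matched pair is within $2^{-n}$.

Apply Theorem 2.1 to $G'$, and write $q(\sigma)=(g_\sigma,\pi_\sigma)$ for $\sigma\in\Gamma$. The homomorphism $\sigma\mapsto\pi_\sigma$ extends continuously to $N$. Hence $N$ acts as a closed permutation group on $X\sqcup\mathbb N$. Define
$$a(z)=\big(o,\ (f_i(z))_{i}\big)\in[0,1]^{X\sqcup\mathbb N}.$$
Since $f_i(z)=(gf_i)(gz)$, the definition of $G'$ gives
$$\sigma a(z)-a(g_\sigma z)\in\ell^2\qquad(\sigma\in\Gamma). \tag{3.1}$$
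Every $g\in G$ equals some $g_\sigma$, so $z'\in Gz$ implies $a(z)\sim_Na(z')$.

Conversely, suppose $\sigma a(z)-a(z')\in\ell^2$ with $\sigma\in N$. The $X$-coordinates show that $\sigma\in\Gamma$. By (3.1), the sequence $f_i(g_\sigma z)-f_i(z')$ is square summable. Each of its terms is repeated infinitely often, so all vanish. Thus $z'=g_\sigma z$. ∎

## 4. Product systems and the upper bound

Hilbert spaces are separable, and inner products are linear in the second variable.

A *product system* is a Borel field of nonzero Hilbert spaces $E(t)$, $t>0$, with an associative Borel multiplication that identifies $E(s)\otimes E(t)$ unitarily with $E(s+t)$. We put $E(0)=\mathbb C$. Either all fibres are infinite dimensional, or $E$ is the trivial system $\mathbb C$.

A *unit* is a nonzero multiplicative Borel section. A system has type I if its units generate it, and type III if it has none. Otherwise it has type $\mathrm{II}_n$, where $n$ is the index of the subsystem generated by its units.

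We use the following facts.

- **(F1)** Two $E_0$-semigroups are cocycle conjugate exactly when their product systems are isomorphic. The gauge group is the automorphism group of the product system [A2].
- **(F2)** Every Borel 2-cocycle on the semigroup $(0,\infty)$ with values in the circle is a Borel coboundary [A2, §3.4].
- **(F3)** The algebras $1_{E(\varepsilon)}\otimes B(E(t-2\varepsilon))\otimes1_{E(\varepsilon)}$, for $\varepsilon>0$, generate $B(E(t))$.

To see (F3), note that the flips $xy\mapsto yx$, for $x\in E(t-s)$ and $y\in E(s)$, form a Borel, hence strongly continuous, representation of $\mathbb R/t\mathbb Z$ (cf. [Li]). An operator localized in either half of $[0,t]$ is thus a strong limit of its small shifts towards the centre.

**Borel structure.** Code an $E_0$-semigroup by the strong-$*$ continuous functions $t\mapsto\alpha_t(e_{ij})$, where $e_{ij}$ are matrix units. The matrix-unit relations, unitality and the semigroup law are Borel conditions. Hence the codes form a standard Borel space.

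A *Borel family* of product systems is a Borel field over $M\times(0,\infty)$ with jointly Borel multiplication. A *Borel operation* is one that preserves such families. One can pass between semigroups and product systems in Borel families, as follows.

In one direction, the fibre $\{T:\alpha_t(x)T=Tx\ \forall x\}$ is identified with the range of $\alpha_t(e_{11})$ by $T\mapsto Te_1$.

In the other direction, use Skeide's explicit construction [Sk]. Choose a unit vector $e\in E(1)$, Borel in the parameter, and put
$$K=\bigotimes_{n\ge1}(E(1),e),\qquad \mathcal H=\int_{(0,1]}^\oplus E(s)\otimes K\,ds .$$
Multiplication and the identification $E(1)\otimes K=K$ give associative unitaries $E(t)\otimes\mathcal H\to\mathcal H$. These define an $E_0$-semigroup with product system $E$. All the formulas are jointly Borel, and Gram–Schmidt identifies $\mathcal H$ with $\ell^2$ in a Borel way.

**Lemma 4.1.** Let $\psi_t:B(E(t))\to B(E'(t))$ be a Borel family of $*$-isomorphisms such that $\psi_{s+t}=\psi_s\otimes\psi_t$ for almost every $(s,t)$. Then $E\cong E'$.

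*Proof.* Fix any $t>0$. For almost all $s<s'<t$,
$$\psi_s\otimes\psi_{t-s}=\psi_s\otimes\psi_{s'-s}\otimes\psi_{t-s'}=\psi_{s'}\otimes\psi_{t-s'}.$$
Thus $s\mapsto\psi_s\otimes\psi_{t-s}$ has an essential value $\tilde\psi_t$, which is Borel in $t$ by averaging. For any $s,t$ and almost every $(a,b)\in(0,s)\times(0,t)$,
$$\tilde\psi_s\otimes\tilde\psi_t=\psi_a\otimes\psi_{s-a}\otimes\psi_b\otimes\psi_{t-b}=\psi_a\otimes\psi_{s-a+b}\otimes\psi_{t-b}=\psi_{s+b}\otimes\psi_{t-b}=\tilde\psi_{s+t}.$$
Choose Borel unitaries implementing $\tilde\psi_t$. They are multiplicative up to a Borel 2-cocycle, which (F2) removes. ∎

**Proof of Theorem A(1).** On $\mathcal E=\int_{(0,\infty)}^\oplus E(t)\,dt$, let $Q$ be multiplication by $e^{-t}$. Define an isometry $\Delta:\mathcal E\to\mathcal E\otimes\mathcal E$ by
$$(\Delta f)(s,t)=(s+t)^{-1/2}f(s+t).$$
Identify $\mathcal E$ with $\ell^2$ in a Borel way. The group $U(\ell^2)$ acts continuously on the Polish space of pairs of contractions $(Q,\Delta)$, with the strong topology, by
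$$u\cdot(Q,\Delta)=(uQu^*,\ (u\otimes u)\Delta u^*).$$

Isomorphic systems give equivalent pairs. Conversely, a unitary intertwining $Q$ and $Q'$ is a direct integral of unitaries $\theta_t$. If it also intertwines $\Delta$ and $\Delta'$, then $\theta_{s+t}=\theta_s\otimes\theta_t$ almost everywhere. Apply Lemma 4.1. ∎

## 5. Extensions over random Cantor sets

### The random sets

For $r>0$, let $P_r$ be the law of a Poisson process $\omega$ on $(0,r)\times(0,\infty)$ with intensity $ds\,\ell^{-3/2}d\ell$. Let $Z$ be the closed range of
$$[0,r]\ni s\longmapsto\sum_{(s',\ell)\in\omega,\ s'\le s}\ell .$$
Almost surely $Z$ is a Lebesgue-null Cantor set with minimum $0$. Its *gaps*, the bounded complementary intervals, correspond in order to the points $(s,\ell)$ of $\omega$ and have lengths $\ell$. The law of large numbers gives
$$r=L(Z):=\lim_{\varepsilon\downarrow0}\tfrac12\sqrt\varepsilon\ \#\{\text{gaps longer than }\varepsilon\}. \tag{5.1}$$
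The same formula on initial pieces of $Z$ recovers $\omega$. We therefore identify $Z$ with $(r,\omega)$, and put $\nu=\int_0^\infty P_r\,dr$.

For a gap $I$, let $Z_I^-$ and $Z_I^+$ be the parts of $Z$ to its left and right, translated to start at $0$. Mecke's formula [LP, Ch. 4] gives, for Borel $h\ge0$,
$$\int\sum_I h(Z_I^-,|I|,Z_I^+)\,d\nu(Z)=\iiint h(Z_1,\ell,Z_2)\,d\nu(Z_1)\,\ell^{-3/2}d\ell\,d\nu(Z_2). \tag{5.2}$$

Define a measure $\mu_t$ on compact subsets of $(0,t)$. It has mass $1$ at $\varnothing$. On nonempty sets it is the image of $dx\otimes\nu$ under $(x,Z)\mapsto x+Z$, restricted to sets inside $(0,t)$. Put $L(\varnothing)=0$.

A fixed point is missed by almost every set. Hence $(Z,Z')\mapsto Z\cup(s+Z')$ identifies the measure spaces for $\mu_s\otimes\mu_t$ and $\mu_{s+t}$, up to null sets. By (5.2),
$$d\mu_{s+t}=\delta(Z,Z')^{-3/2}\,d\mu_s(Z)\,d\mu_t(Z'). \tag{5.3}$$
Here $\delta(Z,Z')$ is the distance between $Z$ and $s+Z'$ if both are nonempty, and is $1$ otherwise. The function $L$ is additive under this concatenation.

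### The product system

The data are two product systems $F,E$, a nonempty countable set $J$, and Borel sections of unit vectors $\eta^j_\ell\in F(\ell)$ for $j\in J$. The sections need not be multiplicative.

Call the components of $(0,t)\setminus Z$ *holes*. A *colouring* is a locally constant map $c:Z\to J$. There are countably many colourings. Each takes finitely many values, and all but finitely many holes $I$ are gaps whose endpoints have a common colour $c(I)$. We can therefore form the infinite tensor products with respect to the indicated reference vectors, and define
$$H_t(Z)=\bigoplus_c\ \bigotimes_{\text{holes }I}\big(F(|I|),\ \eta^{c(I)}_{|I|}\big),\qquad W(t)=\int^\oplus H_t(Z)\otimes E(L(Z))\,d\mu_t(Z).$$

A colouring of $Z\cup(s+Z')$ is a pair of colourings. Concatenation merges the last hole of $Z$ with the first hole of $Z'$. Multiplication in $F$ on these two holes gives a unitary
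$$H_s(Z)\otimes H_t(Z')\to H_{s+t}(Z\cup(s+Z')).$$
Using this and multiplication in $E$, define
$$(\xi\xi')(Z\cup(s+Z'))=\delta(Z,Z')^{3/4}\,\xi(Z)\otimes\xi'(Z').$$
This is unitary by (5.3). It is associative, because either bracketing contributes one factor $|I|^{3/4}$ for each new gap $I$.

For the Borel structure, enumerate holes by decreasing length, breaking ties from left to right. Enumerate colourings by the first step function with rational breakpoints that induces them. Take the elementary tensors that use Borel basis sections of $F$ in finitely many holes and reference vectors elsewhere. They form a countable total family of sections. Their inner products, and the matrix coefficients of the concatenation maps, are Borel. Since the $\mu_t$ are restrictions of one $\sigma$-finite measure, Fubini's theorem makes $W$ a product system. The same argument applies jointly in any Borel parameter on which $E$ and the $\eta^j$ depend.

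Write $W=W(F,(\eta^j),E)$. The fibres over $\varnothing$ form a proper subsystem, which we identify with $F$.

**Lemma 5.1.** Every unit of $W$ lies in $F$.

*Proof.* Let $u$ be a normalized unit, and let $p(t)$ be the squared norm of the projection of $u_t$ onto $F(t)$. Then $p(s+t)=p(s)p(t)$. Under the probability measure $\|u_t(Z)\|^2d\mu_t(Z)$, a given subinterval of length $s$ is missed with probability $p(s)$.

Since $Z$ is nowhere dense, $p$ is not identically zero. So $p(s)=e^{-\lambda s}$ for some finite $\lambda\geq 0$. Divide $(0,t)$ into $n$ equal parts. The expected number of parts meeting $Z$ is $n(1-e^{-\lambda t/n})\le\lambda t$. By Fatou's lemma, $Z$ is almost surely finite, and hence empty. ∎

**Proposition 5.2.** Let $W=W(F,(\eta^j)_{j\in J},E)$ and $W'=W(F,(\zeta^j)_{j\in J'},E')$.

**(a)** Suppose that $E\cong E'$ and $\theta\in\operatorname{Aut}F$. Suppose there is a bijection $j\mapsto j'$ from $J$ to $J'$ such that, for each $j$,
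$$\langle\zeta^{j'}_\ell,\theta_\ell\eta^j_\ell\rangle=1+O(\ell)\qquad(\ell\to0).$$
Then $\theta$ extends to an isomorphism $W\to W'$.

**(b)** Suppose that $\Theta:W\to W'$ is an isomorphism with $\Theta(F)=F$, and put $\theta=\Theta|_F$. For every $j\in J$ there is $j'\in J'$ with
$$\limsup_{\ell\to0}|\langle\zeta^{j'}_\ell,\theta_\ell\eta^j_\ell\rangle|=1.$$

**(c)** If, in (b), $J$ and $J'$ are singletons, then $E\cong E'$.

*Proof.* **(a)** For each colouring, the sum of $|1-\langle\zeta^{c(I)'}_{|I|},\theta_{|I|}\eta^{c(I)}_{|I|}\rangle|$ converges. This is because only finitely many colours occur and $\sum|I|\le t$. Thus $\bigotimes_I\theta_{|I|}$ is a well-defined unitary between the corresponding infinite tensor products. On elementary tensors it is a norm limit of finite modifications of the reference vector. It is therefore Borel and compatible with concatenation. Sum over colourings, tensor with the isomorphism $E\to E'$, and integrate.

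**(b)** The projection onto $W(s)\otimes F(s'-s)\otimes W(t-s')$ is multiplication by the indicator of $\{Z\cap[s,s']=\varnothing\}$. These events, for rational $s,s'$, generate the Borel sets. Since $\Theta_t$ intertwines the projections, it decomposes into unitaries $\Theta_t(Z)$.

Extend $b\in B(F(s'-s))$ by zero to $W(s'-s)$. Then $\Theta_t$ intertwines $1\otimes b\otimes1$ with $1\otimes\theta b\theta^*\otimes1$. Apply this to matrix units and rational $s,s'$, and use (F3). For almost every $Z$, every hole $I$, and every $b\in B(F(|I|))$, we obtain
$$\Theta_t(Z)\,b_I\,\Theta_t(Z)^*=(\theta_{|I|}b\,\theta_{|I|}^*)_I, \tag{5.4}$$
where the subscript indicates the tensor factor on which an operator acts.

Fix one such $Z\ne\varnothing$. In the summand of constant colour $j$, take a nonzero product vector whose factor in each gap $I$ is $\eta^j_{|I|}$. Its image has a nonzero component $\xi$ in the summand of some colouring $c'$. By (5.4), $\xi$ is fixed by the projection onto $\theta\eta^j_{|I|}$ in every gap.

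In an infinite tensor product, the projections onto the reference vector in the $I$th factor tend strongly to $1$ as $I$ leaves every finite set. Applying them to $\xi$ gives
$$|\langle\zeta^{c'(I)}_{|I|},\theta_{|I|}\eta^j_{|I|}\rangle|\longrightarrow1.$$
Some colour $j'$ occurs for infinitely many gaps, which proves (b).

**(c)** With only one colour, the hole algebras generate $B(H_t(Z))$. Taking commutants in (5.4), we see that conjugation by $\Theta_t(Z)$ restricts to an isomorphism
$$\psi_t(Z):B(E(L(Z)))\to B(E'(L(Z))).$$
For every $s,t$, multiplicativity of $\Theta$ gives
$$\psi_{s+t}(Z\cup(s+Z'))=\psi_s(Z)\otimes\psi_t(Z')\quad\text{almost everywhere}.$$

Taking $Z'=\varnothing$ shows that the $\psi_t$ agree almost everywhere with one measurable function, obtained by patching them for integer $t$. Taking $Z=\varnothing$ and using Fubini shows that this function is essentially translation invariant. We may therefore regard it as a function $\psi(\omega)$, defined $\nu$-almost everywhere. Using rational cuts, we obtain
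$$\psi(Z)=\psi(Z_I^-)\otimes\psi(Z_I^+)\quad\text{for $\nu$-almost every $Z$ and all its gaps }I. \tag{5.5}$$

Write $\omega_{a,b}$ for the part of $\omega$ with first coordinate in $(a,b)$, shifted to start at $0$. For almost every $(r,s,\omega)$ with $0<s<r$, equation (5.5) holds for each of $\omega$, $\omega_{0,s}$ and $\omega_{s,r}$. We claim that then
$$\psi(\omega)=\psi(\omega_{0,s})\otimes\psi(\omega_{s,r}). \tag{5.6}$$
Indeed, for every jump time $s_1<s$ of $\omega$, both sides restrict to $\psi(\omega_{0,s_1})$ on $B(E(s_1))\otimes1$. Similarly, they agree on $1\otimes B(E(r-s_2))$ for every jump time $s_2>s$. Jump times are dense, so (F3) proves (5.6).

By (5.2) and (5.5), the right side of (5.6) also equals $\psi(\omega\cup\{(s,\ell)\})$ almost everywhere. Thus, for almost every $r$, adding a point to $\omega$ almost surely leaves $\psi$ unchanged. The Poisson Poincaré inequality [LP, Ch. 18] states that, for a bounded functional $f$,
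$$\operatorname{Var}f\le\int\mathbb E\,|f(\omega\cup\{x\})-f(\omega)|^2\,dm(x),$$
where $m$ is the intensity. Apply it to the countably many matrix coefficients of $\psi$. For almost every $r$, it shows that $\psi(\omega)$ is $P_r$-almost surely a constant $\psi_r$. Equation (5.6) and Lemma 4.1 now give $E\cong E'$. ∎

## 6. Encoding sequences in product systems

**Theorem 6.1.** For every closed $N\le\mathrm{Sym}(X)$ there is a Borel family $(E_a)_{a\in[0,1]^X}$ of type $\mathrm{II}_\infty$ product systems such that $E_a\cong E_{a'}$ exactly when $a\sim_Na'$.

*Proof.* Let $K=\ell^2(X;\mathbb C)$, with standard basis $(e_x)$. Let $F(t)$ be the symmetric Fock space over $L^2((0,t);K)$. The normalized exponential vectors $\varepsilon_t(v)$ of constant functions $v\in K$ are units generating $F$, and
$$\langle\varepsilon_t(v),\varepsilon_t(w)\rangle=\exp\big(-\tfrac t2\|v-w\|^2+it\operatorname{Im}\langle v,w\rangle\big).$$
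By Arveson's theorem [A2, §3.8], the automorphisms of $F$ are exactly the maps
$$\theta_t\varepsilon_t(v)=e^{it(\lambda-\operatorname{Im}\langle b,uv\rangle)}\varepsilon_t(uv+b),\qquad\lambda\in\mathbb R,\ b\in K,\ u\in U(K). \tag{6.1}$$

For $v\ne0$ and $c\in\mathbb R$, let $\eta^{v,c}_\ell$ be the normalization of
$$\varepsilon_\ell(0)+e^{ic}\varepsilon_\ell(v/\ell).$$
If $w\ne w'$, then $\langle\varepsilon_\ell(w'/\ell),\varepsilon_\ell(w/\ell+b)\rangle$ is exponentially small as $\ell\to0$. If $w=w'$, it equals $e^{-i\operatorname{Im}\langle b,w\rangle}+O(\ell)$. Hence, for $\theta$ as in (6.1),
$$\langle\eta^{v',c'}_\ell,\theta_\ell\eta^{v,c}_\ell\rangle=\tfrac12\Big(1+\mathbf 1_{\{uv=v'\}}\,e^{i(c-c'-2\operatorname{Im}\langle b,v'\rangle)}\Big)+O(\ell). \tag{6.2}$$

Enumerate $X=\{x_1,x_2,\dots\}$, and put
$$v_n=\sum_{i=1}^n(i+1)e_{x_i},\qquad V=\{e_x:x\in X\}\cup\bigcup_{n\ge1}Nv_n.$$
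The set $V$ is countable, and the unitaries $u$ with $uV=V$ are exactly the permutations in $N$. Indeed, comparing norms shows that such a $u$ permutes the $e_x$ and preserves each $Nv_n$. It therefore agrees on $x_1,\dots,x_n$ with an element of $N$, for every $n$, and $N$ is closed.

For $v\in V$, let $a(v)$ be the finite sum $\sum_xa_xv_x$. Define
$$E_a=W\big(F,\ (\eta^{v,a(v)})_{v\in V},\ \mathbb C\big).$$
This is a Borel family. By Lemma 5.1, its members have type $\mathrm{II}_\infty$, and every isomorphism between them preserves $F$.

Suppose that $d=\sigma a-a'\in\ell^2$ with $\sigma\in N$. In (6.1), take $u=\sigma$, $b=-id/2$ and $\lambda=0$. For $v'=\sigma v$,
$$2\operatorname{Im}\langle b,v'\rangle=\sum_xd_xv'_x=a(v)-a'(v').$$
By (6.2) and Proposition 5.2(a), $\theta$ extends to an isomorphism $E_a\to E_{a'}$.

Conversely, let $\Theta:E_a\to E_{a'}$ be an isomorphism, with restriction (6.1) to $F$. Proposition 5.2(b) and (6.2) show that, for every $v\in V$,
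$$uv\in V,\qquad a(v)-a'(uv)\equiv2\operatorname{Im}\langle b,uv\rangle\pmod{2\pi}.$$
Applying this also to $\Theta^{-1}$ gives $uV=V$. Thus $u$ is a permutation $\sigma\in N$.

Now take $v=e_x$. Since $|a_x-a'_{\sigma x}|\le1<\pi$, the number $a_x-a'_{\sigma x}$ has the least absolute value in its class modulo $2\pi$. Therefore $|a_x-a'_{\sigma x}|\le2|b_{\sigma x}|$, and
$$\|\sigma a-a'\|\le2\|b\|<\infty. \tag{6.3}$$
So $a\sim_Na'$. ∎

## 7. Recognizing a subsystem by entanglement

**Proposition 7.1.** For every product system $F$ there is a Borel section of unit vectors $\eta$ such that, for all $E,E'$, every isomorphism $W(F,\eta,E)\to W(F,\eta,E')$ maps $F$ onto $F$.

*Proof.* For trivial $F$ this follows from Lemma 5.1. Assume that its fibres are infinite dimensional.

For $\xi\in H_1\otimes H_2$, let $\tau_m(\xi)$ be the squared distance from $\xi$ to the set of sums of $m$ elementary tensors. By the Schmidt decomposition, it equals $\|\xi\|^2$ minus the sum of the $m$ largest eigenvalues of the reduced density operator of $\xi$.

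For a product system $W$ and $\xi\in W(1)$, let $\tau_m(\xi;s)$ be this quantity for the splitting $W(s)\otimes W(1-s)$. Put
$$T_m(\xi)=\int_0^1\tau_m(\xi;s)\,ds.$$
Isomorphisms preserve $T_m$. Passing to a larger product system does not increase it. By dominated convergence, $T_m(\xi)\to0$ as $m\to\infty$.

Choose a dense sequence $(\xi_k)$ in $F(1)$ and positive integers $m_n$ such that
$$T_{m_n}(\xi_k)\le4^{-n}\qquad(k\le n). \tag{7.1}$$
Let $(f_i(t))_i$ be a Borel orthonormal basis of $F(t)$. For $2^{-n-1}<\ell\le2^{-n}$ and $n\geq1$, define
$$\eta_\ell=(4m_n)^{-1/2}\sum_{i=1}^{4m_n}f_i(\ell/3)\otimes f_1(\ell/3)\otimes f_i(\ell/3).$$
For $\ell>1/2$, put $\eta_\ell=f_1(\ell)$. We claim that, in $W=W(F,\eta,E)$ and for every $E$,
$$F(1)=\overline{\{\xi\in W(1):\ 2^nT_{m_n}(\xi)\to0\}}. \tag{7.2}$$
The inclusion from left to right follows from (7.1).

For the converse, let $\xi\in W(1)$. A sum of $m$ elementary tensors in $W(s)\otimes W(1-s)$ has values that are sums of $m$ elementary tensors in the fibres. Hence
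$$T_m(\xi)\ge\int\!\!\int_0^1\tau_m(\xi(Z);s)\,ds\,d\mu_1(Z), \tag{7.3}$$
where the fibre over $Z$ is split at $s\notin Z$.

Fix a typical $Z\ne\varnothing$. By (5.1), for all large $n$ it has a gap $I_n$ of length in $(2^{-n-1},2^{-n}]$. Project $\xi(Z)$ onto the reference vector in that gap. The resulting vectors have the form $\eta_{|I_n|}\otimes\chi_n$, and they converge to $\xi(Z)$.

If $s$ lies in the middle third of $I_n$, the reduced density operator of $\eta_{|I_n|}$ has norm at most $1/(4m_n)$. That of $\eta_{|I_n|}\otimes\chi_n$ therefore has norm at most $\|\chi_n\|^2/(4m_n)$. Thus
$$\tau_{m_n}(\eta_{|I_n|}\otimes\chi_n;s)\ge\tfrac34\|\chi_n\|^2.$$
Since $\sqrt{\tau_m}$ is 1-Lipschitz, it follows for large $n$ that $\tau_{m_n}(\xi(Z);s)\ge\frac12\|\xi(Z)\|^2$ throughout this middle third. That interval has length at least $2^{-n}/6$. By (7.3) and Fatou's lemma,
$$\liminf_n2^nT_{m_n}(\xi)\ge\frac1{12}\int_{Z\ne\varnothing}\|\xi(Z)\|^2d\mu_1(Z).$$
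The right side is positive unless $\xi\in F(1)$. This proves (7.2).

The integers $m_n$ do not depend on $E$. So every isomorphism $\Theta$ as in the statement preserves $F(1)$. For $0<s<1$ this says
$$\Theta_sF(s)\otimes\Theta_{1-s}F(1-s)=F(s)\otimes F(1-s).$$
A tensor product of nonzero closed subspaces determines its factors, so $\Theta_sF(s)=F(s)$. Multiplicativity extends this to all $s>0$. ∎

## 8. Conclusion of the proofs

**Proof of Theorem C.** Put $W_F(E)=W(F,\eta,E)$, with $\eta$ from Proposition 7.1. The operation is Borel by §5, and Lemma 5.1 gives the assertion about units. If $E\cong E'$, apply Proposition 5.2(a) with $\theta=\mathrm{id}$. The converse follows from Propositions 7.1 and 5.2(c). ∎

**Proof of Theorem A(2).** For type $\mathrm{II}_n$, let $F$ be the type I system of index $n$, with $F=\mathbb C$ when $n=0$. For type III, let $F$ be any type III system [P1]. By Theorem C, every $W_F(E)$ has the required type. Theorems 3.1, 6.1 and C give
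$$z'\in Gz\iff a(z)\sim_Na(z')\iff E_{a(z)}\cong E_{a(z')}\iff W_F(E_{a(z)})\cong W_F(E_{a(z')}).$$
Pass to a Borel family of $E_0$-semigroups as in §4, and apply (F1). ∎

**Proof of Corollary D.** Conjugacy is the orbit relation of a Borel action of $U(\ell^2)$. For the lower bound, let $u$ be the distinguished unit of $W=W_{\mathbb C}(E)$. Let $\mathcal H$ be the inductive limit of the $W(t)$ under the maps $\xi\mapsto\xi u_s$. Multiplication gives unitaries $W(t)\otimes\mathcal H\to\mathcal H$, and hence an $E_0$-semigroup with product system $W$, depending on $E$ in a Borel way.

An isomorphism $E\cong E'$ gives an isomorphism $W\cong W'$ preserving $u$, and hence a conjugacy of these semigroups. Conversely, conjugacy implies $W\cong W'$, and so $E\cong E'$. Taking $E=E_{a(z)}$ proves the first assertion.

For the second, let $G$ be a Polish group. Take $N,o,q$ from Theorem 2.1, and form the system $E_o$ of Theorem 6.1. The proof of that theorem gives a surjective homomorphism
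$$\operatorname{Aut}(E_o)\to\Gamma(N,o),\qquad\Theta\mapsto\sigma.$$
Give $\operatorname{Aut}(E_o)$ the topology of strong convergence on fibres. If $\Theta\to\mathrm{id}$, then for every $v\in K$,
$$|\langle\varepsilon_1(v),\Theta_1\varepsilon_1(v)\rangle|=e^{-\|uv+b-v\|^2/2}\longrightarrow1.$$
Thus $b\to0$ and $\sigma\to1$ pointwise. By (6.3), $\|\sigma o-o\|\to0$ as well, so the homomorphism is continuous. Compose it with $q$. ∎
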